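\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{eg}[theorem]{Example}

\newcommand{\cost}{\operatorname{cost}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}

\title{\textbf{On the cost of fundamental groups of projective and K\"ahler manifolds}}
\author{Claude}
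\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Galois covering of a compact K\"ahler manifold whose group has cost greater than one comes, up to finite groups, from a fibration over a curve of genus at least two. The main tool is a connectedness theorem of Lefschetz type for a random family of real hypersurfaces. As an application, an infinite K\"ahler group has cost one unless it is virtually a hyperbolic surface group. This strengthens Gromov's theorem on the first $\ell^2$-Betti number, and it answers Gaboriau's question on cost and $\ell^2$-Betti numbers for the fundamental groups of all smooth projective varieties and all compact K\"ahler manifolds.
\end{abstract}
\maketitle
\tableofcontents
\numberwithin{equation}{section}

\section{Introduction}
All varieties are complex and all manifolds are connected.

A guiding principle in the study of varieties of general type is that a variety of large volume behaves well unless it is fibered in varieties of bounded volume. For the bicanonical map this is a theorem of Chen and Jiang \cite[Theorem 6.8]{CJ17}, whose proof was completed by Wang \cite[Theorem 1.2]{Wan25}. We study the same alternative for the fundamental group instead of the pluricanonical systems.

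The simplest varieties of large volume are the finite \'etale covers $X_i$ of a fixed $X$. One may ask whether the number of generators of $\pi_1(X_i)$ is small compared with $\operatorname{vol}(X_i)$ unless the $X_i$ are fibered in varieties of bounded volume. For the first Betti number the answer is known. Along a tower of Galois covers converging to the universal cover, $b_1(X_i)/\deg(X_i/X)$ tends to the $\ell^2$-Betti number $\beta_1^{(2)}(\pi_1(X))$ by L\"uck \cite{Luc94}, and Gromov proved the following theorem.

\begin{theorem}(\cite{Gro89}, see also \cite{ABR92})\label{gromov}
Let $X$ be a compact K\"ahler manifold. If $\beta_1^{(2)}(\pi_1(X))>0$, then $\pi_1(X)$ is commensurable with the fundamental group of a curve of genus at least $2$.
\end{theorem}

The invariant which counts generators per sheet, rather than homology classes, is the \emph{cost} of Levitt and Gaboriau \cite{Gab00}. Our main result establishes the alternative for the cost, and for every Galois covering.

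\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold and $\pi_1(X)\to Q$ a surjection onto an infinite group. Then $\cost(Q)=1$, unless there exist a finite \'etale cover $X'\to X$ and a fibration $X'\to C$ over a curve of genus at least $2$ such that the fundamental group of a general fiber has finite image in $Q$.
\end{theorem}

Here a fibration is a surjective holomorphic map with connected fibers. In the second case, every finite cover of $X'$ defined by a subgroup of $Q$ is fibered in covers of bounded degree of the fibers of $X'\to C$. So for $X$ of general type these covers have fibrations with fibers of bounded volume, as in the theorem of Chen and Jiang.

We use the following form of the definition of cost, see \cite{KM04} and \cite[Section 1]{HP20}.

\begin{definition}
Let $Q$ be an infinite finitely generated group. Then
$$\cost(Q)=\inf_G\ \tfrac12\,\E[\deg_G(1)],$$
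where $G$ runs over the random connected graphs with vertex set $Q$ whose law is invariant under left multiplication.
\end{definition}

Equivalently, $\cost(Q)$ is the infimum of the costs of the free probability measure preserving actions of $Q$. A chain of finite index normal subgroups $Q_i$ with trivial intersection gives one such action. By Ab\'ert and Nikolov \cite{AN12} its cost is $1+\lim d(Q_i)/[Q:Q_i]$, where $d$ is the least number of generators.

\begin{eg}
Let $X=C\times Z$, where $C$ is a curve of genus $g\geq 2$ and $Z$ is simply connected. Then $\cost(\pi_1(X))=2g-1$, and every finite \'etale cover of $X$ is fibered in copies of $Z$. Thus the second case of Theorem \ref{main} does occur.
\end{eg}

Gaboriau proved that $\cost(Q)\geq 1+\beta_1^{(2)}(Q)$ and asked about the converse.

\begin{question}(\cite{Gab02})\label{question}
Is $\cost(Q)=1+\beta_1^{(2)}(Q)$ for every infinite group $Q$?
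\end{question}

Cost one is known for amenable groups and for groups with an infinite finitely generated normal subgroup of infinite index (see \cite{Gab00,KM04}), for lattices of higher rank (see \cite{Gab00,FMW23}), and for groups with property (T) by Hutchcroft and Pete \cite{HP20}. Together with \cite{NR01}, these results answer Question \ref{question} for $\pi_1(X)$ when some finite \'etale cover of $X$ is irregular. Using Theorem \ref{main}, we answer it for all K\"ahler groups, with no assumption of linearity or residual finiteness.

\begin{theorem}\label{main2}
Let $\Gamma$ be the fundamental group of a compact K\"ahler manifold, and assume that $\Gamma$ is infinite. Then
$$\cost(\Gamma)=1+\beta_1^{(2)}(\Gamma).$$
This number is $1$ unless a subgroup of finite index in $\Gamma$ is isomorphic to the fundamental group of a curve of genus at least $2$.
\end{theorem}

Theorem \ref{main2} contains Theorem \ref{gromov}. Since the cost of a group is an infimum over all actions, our results do not determine the growth of $d(\pi_1(X_i))$ along a prescribed tower, and we do not settle that question.

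We now describe the method. To prove cost one, it suffices to find an invariant random connected subset of arbitrarily small density in the covering space. If $Q$ does not have property (T), the covering carries an equivariant pluriharmonic map to a Hilbert space. We pull back two widely spaced families of random parallel hyperplanes. When the map has rank at least two, a neighborhood of these walls supports a closed $(1,1)$-form of positive self-intersection, so it behaves like an ample divisor. The Hodge index theorem, with coefficients in the space of $L^2$ functions on its connected components, then selects a component invariantly. In rank one, known factorization theorems produce a fibration.

This use of positive self-intersection is modeled on the weak Lefschetz theorems of Nori \cite{Nor83} and Napier--Ramachandran \cite{NR98}. Gaussian hyperplanes attached to an affine action appear in Robertson--Steger \cite{RS98}. The reduction to sparse connected sets is taken from \cite{HP20}. Sparse walls were used to bound the number of generators in towers of finite covers by Lackenby \cite{Lac05}.

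\section{Preliminaries}

\subsection{The cost of a group}
\begin{theorem}\label{costfacts}
Let $Q$ be an infinite finitely generated group.
\begin{enumerate}
\item (\cite{Gab02}) $\cost(Q)\geq 1+\beta_1^{(2)}(Q)\geq 1$.
\item (\cite{Gab00,KM04}) If $Q'\subseteq Q$ has finite index, then $\cost(Q')-1=[Q:Q'](\cost(Q)-1)$.
\item (\cite{Gab00}) If $Q$ is amenable, then $\cost(Q)=1$. If $Q$ is the fundamental group of a curve of genus $g\geq 2$, then $\cost(Q)=2g-1$.
\item (\cite{HP20}) If $Q$ has property (T), then $\cost(Q)=1$.
\end{enumerate}
\end{theorem}

The next two lemmas are known, see \cite[Section 2]{HP20} and \cite{KM04}. We include the short proofs.

\begin{lemma}\label{sparse}
Let $Q$ be an infinite finitely generated group. Assume that for every $\varepsilon>0$ there is a random nonempty connected graph $G$, with vertex set $V\subseteq Q$ and with $Q$-invariant law, such that $\E[\deg_G(1)]<\varepsilon$. Here $\deg_G(1)=0$ if $1\notin V$. Then $\cost(Q)=1$.
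\end{lemma}
\begin{proof}
Fix a Cayley graph of $Q$. From each $g\notin V$ draw one edge to a neighbor of $g$ which is closer to $V$, chosen uniformly and independently. Together with $G$ this gives an invariant random connected graph with vertex set $Q$. The expected number of new edges leaving $1$ is at most $1$. By invariance it equals the expected number of new edges arriving at $1$. Hence $\cost(Q)\leq 1+\varepsilon/2$.
\end{proof}

\begin{lemma}\label{normal}
If a finitely generated group $Q$ has an infinite finitely generated normal subgroup $\Phi$ of infinite index, then $\cost(Q)=1$.
\end{lemma}
\begin{proof}
Let $S$ be a finite generating set of $\Phi$. Keep each coset of $\Phi$ independently with probability $\varepsilon$, and let $V$ be the union of the kept cosets. Almost surely $V\neq\emptyset$. Join $g$ to $gs$ for all $g\in V$ and $s\in S$. Choose $\varepsilon_q>0$ for $q\in Q\setminus\{1\}$ with $\sum\varepsilon_q\leq\varepsilon$. Whenever $g,gq\in V$, join them independently with probability $\varepsilon_q$. Two kept cosets $g\Phi$ and $gq\Phi$ contain the infinitely many pairs $(g\varphi,g\varphi q)$, $\varphi\in\Phi$, so they are almost surely joined. The graph is therefore connected, and its expected degree at $1$ is at most $2(|S|+1)\varepsilon$. Apply Lemma \ref{sparse}.
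\end{proof}

\subsection{Equivariant pluriharmonic maps}\label{setting}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ and $Y\to X$ a Galois covering with group $Q$. Hilbert spaces are always separable.

Let $\pi$ be an orthogonal representation of $Q$ on a real Hilbert space $\cK$. A $\cK$-valued form $\Xi$ on $Y$ is \emph{equivariant} if $g^*\Xi=\pi(g)\Xi$ for all $g\in Q$. For two such forms, the wedge product followed by the inner product is a form $\langle\Xi\wedge\Xi'\rangle$ on $X$. If $n\geq 2$ and $\Xi$ is real of type $(1,1)$, then diagonalizing each coordinate of $\Xi$ with respect to $\omega$ gives
\begin{equation}\label{pointwise}
n(n-1)\,\langle\Xi\wedge\Xi\rangle\wedge\omega^{n-2}=\big(|\tr_\omega\Xi|^2-|\Xi|^2\big)\,\omega^n .
\end{equation}

\begin{theorem}(\cite{Mok95,KS97,Sha00})\label{mok}
If $Q$ does not have property (T), then there exist an action of $Q$ by affine isometries on a real Hilbert space $\cH$ and a nonconstant equivariant pluriharmonic map $u:Y\to\cH$.
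\end{theorem}

\begin{remark}
The theorem is often stated for $Q=\pi_1(X)$, so we recall why it holds for any $Q$. By \cite[Theorem 6.1]{Sha00}, $Q$ has an affine isometric action without almost fixed points. Let $\pi$ be its linear part and $u_0$ a smooth equivariant map. Subtract from $du_0$ its orthogonal projection to the $L^2$-closure of the differentials of smooth $\pi$-equivariant maps. By the Poincar\'e inequality the result is nonzero and is exact on $Y$, say equal to $du$. Then $u$ is harmonic and equivariant for an affine action with linear part $\pi$. For $n\geq2$, Stokes' theorem and \eqref{pointwise} with $\Xi=\ddb u$ show that $u$ is pluriharmonic.
\end{remark}

\begin{definition}
Write $u=(u_j)$ in an orthonormal basis of $\cH$. We say that $u$ has \emph{rank at least two} if $\partial u_j\wedge\partial u_k\not\equiv0$ for some $j,k$. Otherwise a nonconstant $u$ has \emph{rank one}.
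\end{definition}

\begin{remark}\label{nofixed}
If $u$ is nonconstant, then no subgroup of finite index in $Q$ fixes a point $v\in\cH$. Otherwise $|u-v|^2$ descends to a compact manifold, and integrating its Laplacian gives $du=0$.
\end{remark}

\subsection{Fibrations over curves}
For a fibration $f:X\to C$ over a curve, the \emph{fiber group} of $f$ is the image in $\pi_1(X)$ of the fundamental group of a smooth fiber.

\begin{lemma}(see \cite{Cat03})\label{orbifold}
The fiber group of $f$ is finitely generated and normal. The quotient of $\pi_1(X)$ by it is the orbifold fundamental group $\pi_1^{\mathrm{orb}}(C)$ defined by the multiple fibers.
\end{lemma}

If $\pi_1^{\mathrm{orb}}(C)$ is not amenable, it contains with finite index the fundamental group of a curve $C'$ of genus at least $2$. The corresponding \'etale cover of $X$ fibers over $C'$ without multiple fibers and with the same fiber group.

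\begin{theorem}\label{factor}
Let $X$ be a compact K\"ahler manifold.
\begin{enumerate}
\item (\cite{NR01}, see also \cite{Del10}) If the kernel of a surjection $\pi_1(X)\to\Z$ is not finitely generated, then it contains the fiber group of a fibration of $X$ over a curve.
\item (\cite{GS92}, see also \cite{Del08}) Let $\pi_1(X)$ act on a simplicial tree with no fixed point and no finite orbit of ends. Then a finite \'etale cover of $X$ has a fibration over a curve whose fiber group acts trivially on the minimal invariant subtree.
\end{enumerate}
\end{theorem}

\subsection{Representations of rank two}
For projective $X$ the following statement is contained in the work of Corlette and Simpson \cite{CS08}. We recall their argument, which applies to K\"ahler manifolds. Write $\widetilde X$ for the universal cover and $\D$ for the unit disc.

\begin{proposition}\label{ranktwo}
Let $X$ be a compact K\"ahler manifold and $\rho:\pi_1(X)\to\SL_2(\C)$ a representation whose image $\Lambda$ is torsion free and not virtually solvable. Then one of the following holds:
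\begin{enumerate}
\item a finite \'etale cover of $X$ has a fibration over a curve whose fiber group lies in $\ker\rho$;
\item for some $r\geq1$, the group $\Lambda$ acts freely and properly discontinuously on $\D^r$ through $\operatorname{Aut}(\D)^r$, and there is a nonconstant equivariant holomorphic map $\widetilde X\to\D^r$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume that (1) fails. Let $k$ be a field with a discrete valuation and $\rho':\pi_1(X)\to\SL_2(k)$ a representation such that $\rho'(\gamma)=\pm1$ implies $\rho(\gamma)=\pm1$. We claim that all traces of $\rho'$ lie in the valuation ring. Otherwise $\rho'$ has no fixed point on the Bruhat--Tits tree. It has no finite orbit of ends because its image is not virtually solvable. An element acting trivially on the minimal subtree fixes three points of the projective line, so it is $\pm1$. Since $-1\notin\Lambda$, Theorem \ref{factor}(2) now gives (1), a contradiction.

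Apply the claim to the tautological representation over the function field of an irreducible curve in $\operatorname{Hom}(\pi_1(X),\SL_2(\C))$ through $\rho$. The traces have no poles, so they are constant along the curve. Thus $\rho$ is rigid, and after conjugation it is defined over a number field $k$. The claim, applied to the finite places of $k$, shows that the traces of $\rho$ are algebraic integers. An element $\lambda\in\Lambda$ is determined by the four numbers $\tr(\lambda\lambda_j)$, where $\lambda_1,\dots,\lambda_4\in\Lambda$ form a basis of the matrix algebra. Hence $\Lambda$ is discrete in $\prod_\sigma\SL_2(\C)$, where $\sigma$ runs over the embeddings of $k$ into $\C$.

Each $\rho^\sigma$ is irreducible and rigid, so it underlies a complex variation of Hodge structure by \cite[Lemma 4.5]{Sim92}. Therefore it is either unitary, or it has values in a conjugate of $\operatorname{SU}(1,1)$ and has a holomorphic period map $\widetilde X\to\D$. The group $\Lambda$ remains discrete after the unitary factors are removed. The product of the period maps gives (2). It is nonconstant because $\Lambda$ is infinite and acts freely.
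\end{proof}

\section{A random family of walls with the connectedness property}
We keep the notation of Section \ref{setting} and assume $n\geq2$.

\subsection{A Hodge index theorem}
For a smooth closed equivariant real $(1,1)$-form $\Xi$ with values in $\cK$, put
$$I(\Xi)=\int_X\langle\Xi\wedge\Xi\rangle\wedge\omega^{n-2}.$$

\begin{lemma}\label{hodge}
If $I(\Xi)>0$, then $\cK$ contains a nonzero $Q$-invariant vector.
\end{lemma}
\begin{proof}
Let $\Delta=\tr_\omega\ddb$. Since $\omega$ is K\"ahler, $\Delta$ is a multiple of the Riemannian Laplacian. For every smooth equivariant map $\varphi:Y\to\cK$, Stokes' theorem and \eqref{pointwise} give
$$I(\Xi)=I(\Xi-\ddb\varphi)\leq\frac1{n(n-1)}\int_X|\tr_\omega\Xi-\Delta\varphi|^2\,\omega^n .$$
So the maps $\Delta\varphi$ are not dense in the Hilbert space of equivariant $L^2$ maps $Y\to\cK$. Choose a nonzero $\psi$ orthogonal to all of them, and write $\psi=(\psi_j)$ in an orthonormal basis $(e_j)$ of $\cK$.

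For a compactly supported smooth function $\chi$ on $Y$, take
$$\varphi(y)=\sum_{g\in Q}\chi(g^{-1}y)\,\pi(g)e_j .$$
Orthogonality becomes $\int_Y\psi_j\,\Delta\chi\;\omega^n=0$. Hence each $\psi_j$ is harmonic. Interior elliptic estimates, summed over $j$, show that $\psi$ is smooth. The function $|\psi|^2$ descends to $X$, and integrating its Laplacian gives $d\psi=0$. Thus $\psi$ is a nonzero constant vector, and it is invariant by equivariance.
\end{proof}

Note that $\cK$ is allowed to have almost invariant vectors. The proof uses only the closure of the image of $\Delta$.

\subsection{Random walls}
Let $u=(u_j):Y\to\cH$ be an equivariant pluriharmonic map of rank at least two. Fix $t>0$ and an open arc $J\subset\R/\Z$ of length $\delta>0$.

Let $\xi_1,\xi_2,\dots$ be independent standard real Gaussian variables, and let $\tau$ be uniform in $\R/\Z$ and independent of them. Since $\sum u_j^2$ is locally bounded, the series $\sum\xi_ju_j$ converges almost surely in $L^2_{\mathrm{loc}}$. Its terms are pluriharmonic, so it converges in $C^\infty_{\mathrm{loc}}$ to a pluriharmonic function. By elliptic estimates, all $C^k$-norms of the sum on compact sets have finite moments of every order. Define
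$$h=\tau+t\sum_j\xi_ju_j\ :\ Y\longrightarrow\R/\Z .$$

The law of $h$ is $Q$-invariant. Indeed, $dh$ is a centered Gaussian form with covariance $t^2\langle du(y),du(y')\rangle$, which is $Q$-invariant. Moreover, at every point $y$ the value $h(y)$ is uniform and independent of $dh$, and $h$ is determined by $dh$ and $h(y)$.

\begin{definition}
Let $\Omega=C^\infty(Y,\R/\Z)^2$, and let $\PP$ be the law of a pair $w=(h_1,h_2)$ of independent copies of $h$. The \emph{random family of walls} is the open set
$$U_w=h_1^{-1}(J)\cup h_2^{-1}(J)\subseteq Y .$$
\end{definition}

The group $Q$ acts on $\Omega$ by $gw=w\circ g^{-1}$. It preserves $\PP$, and $U_{gw}=gU_w$.

\begin{lemma}\label{density}
For every relatively compact set $B\subset Y$ there is a constant $c_B$, independent of $t$ and $\delta$, such that
$$\PP(U_w\cap B\neq\emptyset)\leq2(\delta+c_Bt).$$
\end{lemma}
\begin{proof}
Let $o$ be the oscillation of $\sum\xi_ju_j$ on $B$, and put $c_B=\E[o]$. Given the $\xi_j$, the set $h(B)$ lies in a uniformly rotated arc of length at most $to$. This arc meets $J$ with probability at most $\delta+to$.
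\end{proof}

Choose a smooth function $\kappa\geq0$ on $\R/\Z$ with compact support in $J$ and integral $1$. For $a=1,2$ let $\alpha_a=i\,\partial h_a\wedge\bar\partial h_a$, and put
$$\eta_w=\kappa(h_1)\,\alpha_1+\kappa(h_2)\,\alpha_2 .$$

\begin{lemma}\label{positive}
Almost surely $\eta_w$ is a closed real $(1,1)$-form whose support is contained in $U_w$. For every $Q$-invariant set $A\subseteq\Omega$ with $\PP(A)>0$, the form $\E[1_A\,\eta_w\wedge\eta_w]$ descends to $X$ and
$$\int_X\E[1_A\,\eta_w\wedge\eta_w]\wedge\omega^{n-2}>0 .$$
\end{lemma}
\begin{proof}
The assertion on the support is clear. Since $\kappa-1$ has integral zero, there is a smooth function $b$ on $\R/\Z$ with $b''=\kappa-1$. Put $\alpha=\alpha_1+\alpha_2$ and $\phi=b(h_1)+b(h_2)$. The $h_a$ are pluriharmonic, so $\alpha$ is closed and
$$\eta_w=\alpha+\ddb\phi .$$
Hence $\eta_w$ is closed, and $\eta_w^2-\alpha^2=\ddb\big(\phi\,(\eta_w+\alpha)\big)$.

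The forms $\E[1_A\eta_w^2]$, $\E[1_A\alpha^2]$ and $\E[1_A\phi(\eta_w+\alpha)]$ are $Q$-invariant. By the moment bounds they are smooth and may be differentiated under the expectation. Stokes' theorem on $X$ gives
$$\int_X\E[1_A\eta_w^2]\wedge\omega^{n-2}=2\int_X\E[1_A\,\alpha_1\wedge\alpha_2]\wedge\omega^{n-2}.$$
The form $\alpha_1\wedge\alpha_2\wedge\omega^{n-2}$ is a positive multiple of $|\partial h_1\wedge\partial h_2|^2\omega^n$. Choose a point $y$ at which the $\partial u_j(y)$ span a complex space of dimension at least two. Then $\partial h_1(y)$ and $\partial h_2(y)$ are independent nondegenerate Gaussian vectors in the real span of the $\partial u_j(y)$. Their wedge product is a polynomial which does not vanish identically, so it is almost surely nonzero. Thus the last integrand is continuous, nonnegative, and positive at the image of $y$.
\end{proof}

\subsection{The connectedness property}
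Let $\widehat\Omega$ be the set of pairs $(w,D)$, where $w\in\Omega$ and $D$ is a connected component of $U_w$. Fix a dense sequence $(y_i)$ in $Y$, and label each component by the least $i$ such that it contains $y_i$. The condition that $y_i$ and $y_j$ lie in the same component of $U_w$ is open in $w$. So the labels identify $\widehat\Omega$ with a Borel subset of $\Omega\times\mathbb N$, and the action $g(w,D)=(gw,gD)$ is Borel.

\begin{definition}
The random family of walls has the \emph{connectedness property} if there is a $Q$-invariant probability measure on $\widehat\Omega$ whose projection to $\Omega$ is $\PP$.
\end{definition}

\begin{proposition}\label{connected}
For all $t$ and $J$, the random family of walls has the connectedness property.
\end{proposition}
\begin{proof}
Give $\widehat\Omega$ the measure $\widehat\PP$ obtained by integrating the counting measures of the fibers against $\PP$. It is $\sigma$-finite and $Q$-invariant. For an invariant set $A\subseteq\Omega$ with $\PP(A)>0$, let $\cK_A$ be the space of real $L^2$ functions on the part of $\widehat\Omega$ over $A$. It carries the orthogonal representation $(\pi(g)\psi)(w,D)=\psi(g^{-1}w,g^{-1}D)$.

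We first show that $\cK_A$ has a nonzero invariant vector. The support of $\eta_w$ is a closed subset of $Y$ contained in $U_w$. Hence for each component $D$ the form $\eta_{w,D}=1_D\,\eta_w$ is smooth and closed on $Y$. Define a $\cK_A$-valued $(1,1)$-form by
$$\Xi(y)(w,D)=\eta_{w,D}(y).$$
For fixed $w$ the forms $\eta_{w,D}$ have disjoint supports. So for every relatively compact coordinate ball $B$ and every $k$,
$$\E\Big[1_A\sum_D\|\eta_{w,D}\|^2_{W^{k,2}(B)}\Big]=\E\big[1_A\|\eta_w\|^2_{W^{k,2}(B)}\big]<\infty .$$
By the Sobolev embedding theorem, $\Xi$ is a smooth closed $\cK_A$-valued form. It is equivariant because $g^*\eta_{w,D}=\eta_{g^{-1}w,\,g^{-1}D}$. Using the disjoint supports again,
$$\langle\Xi\wedge\Xi\rangle=\E\Big[1_A\sum_D\eta_{w,D}\wedge\eta_{w,D}\Big]=\E[1_A\,\eta_w\wedge\eta_w].$$
Lemma \ref{positive} gives $I(\Xi)>0$, and Lemma \ref{hodge} gives the invariant vector.

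Now let $(\psi_j)$ be an orthonormal basis of the space of invariant vectors in $\cK_\Omega$. Put
$$\Psi=\sum_j2^{-j}\psi_j^2,\qquad m(w)=\sum_D\Psi(w,D).$$
The function $m$ is invariant and integrable. Every invariant vector vanishes over the invariant set $A=\{m=0\}$, so $\PP(A)=0$ by the previous paragraph. The measure $(\Psi/m)\,\widehat\PP$ is the required one.
\end{proof}

\begin{theorem}\label{costone}
Let $Y\to X$ be a Galois covering of a compact K\"ahler manifold with group $Q$. If $Y$ carries a pluriharmonic map of rank at least two to a Hilbert space, equivariant for an affine isometric action of $Q$, then $\cost(Q)=1$.
\end{theorem}
\begin{proof}
The group $Q$ is infinite by Remark \ref{nofixed}. Choose a relatively compact open set $B\subset Y$ whose translates cover $Y$. Let $N_B$ be the number of $g\in Q$ with $gB\cap B\neq\emptyset$.

Choose $(w,D)$ at random according to the measure given by Proposition \ref{connected}. Let $G$ be the graph with vertex set $\{g\in Q: gB\cap D\neq\emptyset\}$, in which distinct vertices $g,g'$ are joined when $gB\cap g'B\neq\emptyset$. The open sets $gB\cap D$ cover the nonempty connected set $D$, so $G$ is nonempty and connected. Its law is $Q$-invariant. Since $w$ has law $\PP$, Lemma \ref{density} gives
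$$\E[\deg_G(1)]\leq N_B\,\PP(U_w\cap B\neq\emptyset)\leq2N_B(\delta+c_Bt).$$
Let $\delta$ and $t$ tend to zero and apply Lemma \ref{sparse}.
\end{proof}

\section{Proof of Theorem \ref{main}}
It remains to treat maps of rank one. We use the classical construction of the Riemann surface of an analytic curve.

\begin{lemma}\label{leaf}
Let a group $\Gamma$ act holomorphically on a simply connected complex manifold $M$, and by affine unitary maps $A_\gamma$ on a complex Hilbert space $\cH'$. Let $F:M\to\cH'$ be a nonconstant equivariant holomorphic map whose differential has rank at most one everywhere. Then there exist $S\in\{\C,\D\}$, a homomorphism $\rho:\Gamma\to\operatorname{Aut}(S)$ and holomorphic maps $p:M\to S$ and $\phi:S\to\cH'$ such that
$$F=\phi\circ p,\qquad p\circ\gamma=\rho(\gamma)\circ p,\qquad\phi\circ\rho(\gamma)=A_\gamma\circ\phi .$$
\end{lemma}
\begin{proof}
We start with a local statement.

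$(*)$ \emph{Let $\varphi$ be an injective holomorphic map from a disc around $0$ to $\cH'$. Let $G:Z\to\cH'$ be a holomorphic map on a complex manifold with $G(z)=\varphi(0)$. Assume that for every smaller disc $\Delta$ around $0$, every neighborhood of $z$ contains a nonempty open set which $G$ maps into $\varphi(\Delta)$. Then $G=\varphi\circ q$ near $z$, with $q$ holomorphic and $q(z)=0$.}

To prove it, choose a continuous affine function $\ell$ on $\cH'$ and a coordinate $s$ such that $\ell(\varphi(s))=s^k$ on a closed disc $|s|\leq r$. Shrink $Z$ so that it is connected and $|\ell\circ G|<r^k$. For each continuous linear form $\lambda$, the function
$$z'\longmapsto\prod_{s^k=\ell(G(z'))}\lambda\big(G(z')-\varphi(s)\big)$$
is holomorphic and vanishes on an open set, so it vanishes identically. A complex vector space is not a finite union of proper subspaces. Hence for each $z'$ we have $G(z')=\varphi(s)$ for one of these $s$. The map $q=\varphi^{-1}\circ G$ is continuous and $q^k=\ell\circ G$ is holomorphic, so $q$ is holomorphic. This proves $(*)$.

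Call a germ of an injective holomorphic map $(\C,0)\to\cH'$, up to reparametrization, a \emph{branch}. An injective holomorphic disc defines a branch at each of its points. These charts make the set $\mathcal B$ of branches a possibly disconnected complex manifold of dimension one. It is Hausdorff: if two branches have no disjoint neighborhoods, then $(*)$ shows that they are equal. The $A_\gamma$ act on $\mathcal B$, and evaluation at the center is an equivariant holomorphic map $\mathcal B\to\cH'$.

Let $x\in M$, and choose a small embedded disc $T$ centered at $x$ on which $F$ is nonconstant. Choose $\ell$ and a coordinate $s$ on $T$ with $\ell\circ F=s^k$. Let $d$ be the greatest common divisor of the positive exponents in the Taylor series of $F|_T$. Then $F|_T=\varphi(s^d)$ with $\varphi$ injective near $0$. Near any point of $T\setminus\{x\}$ the map $F$ is a function of $\ell\circ F$, because $dF$ has rank one. So $F$ maps a neighborhood of this point into the image of a small part of $T$. By $(*)$ we have $F=\varphi\circ q$ near $x$.

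Such a $q$ is open. Hence $(*)$ also shows that the branch of $\varphi$ at $q(x')$ depends only on $x'$, and not on the factorization. We obtain an equivariant open holomorphic map $M\to\mathcal B$ through which $F$ factors. Its image is a connected Riemann surface $\Sigma$ with a nonconstant holomorphic function, so the universal cover $S$ of $\Sigma$ is $\C$ or $\D$. Lift $M\to\Sigma$ to $p:M\to S$, and let $\phi$ be the composite $S\to\Sigma\to\cH'$. Finally, let $\rho(\gamma)$ be the unique lift to $S$ of the action of $\gamma$ on $\Sigma$ with $p\circ\gamma=\rho(\gamma)\circ p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\Gamma=\pi_1(X)$ and $N=\ker(\Gamma\to Q)$, and let $Y=\widetilde X/N$. Assume that $\cost(Q)>1$. By Theorem \ref{costfacts}, every subgroup of finite index in $Q$ has cost greater than one and is not amenable. We first reduce the theorem to the following statement.

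$(\dagger)$ \emph{Some finite \'etale cover $X'$ of $X$ has a fibration over a curve $C$ whose fiber group maps to a subgroup $\Phi$ of infinite index in $Q$.}

Assume $(\dagger)$, and let $Q'$ be the image of $\pi_1(X')$ in $Q$. By Lemma \ref{orbifold}, $\Phi$ is a finitely generated normal subgroup of $Q'$. By Lemma \ref{normal} it is finite. The group $\pi_1^{\mathrm{orb}}(C)$ surjects onto $Q'/\Phi$, so it is not amenable. After a further finite \'etale cover the base has genus at least $2$, and the theorem follows.

We now prove $(\dagger)$. By Theorem \ref{costfacts}(4), $Q$ does not have property (T). Theorem \ref{mok} gives a nonconstant equivariant pluriharmonic map $u:Y\to\cH$. By Theorem \ref{costone} it has rank one. We regard $u$ as a map on $\widetilde X$. The form $2\partial u$ is closed and holomorphic, so it has a primitive
$$F:\widetilde X\to\cH\otimes\C\qquad\text{with}\qquad\operatorname{Re}F=u .$$
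This map is equivariant for an affine unitary action of $\Gamma$, and $dF$ has rank at most one. Let $S$, $\rho$, $p$, $\phi$ be given by Lemma \ref{leaf}.

\smallskip
\emph{Case 1: $S=\C$.} Write $\rho(\gamma)z=az+b$. Then $|a|\,|\phi'(az+b)|=|\phi'(z)|$. If $|a|<1$, iterating this identity gives $\phi'=0$, which is impossible. The same argument applies to $\gamma^{-1}$, so $|a|=1$ for all $\gamma$. Thus the plurisubharmonic function $|\phi'\circ p|^2$ descends to $X$ and is constant. A holomorphic map of constant norm to a Hilbert space is constant, so $\phi$ is affine.

It follows that the real affine span $E$ of $u(Y)$ has dimension at most two. The image of $Q$ in the isometry group of $E$ is finitely generated and solvable, and it is infinite by Remark \ref{nofixed}. Therefore a subgroup $Q'$ of finite index in $Q$ surjects onto $\Z$. The kernel of $Q'\to\Z$ is infinite because $Q'$ is not amenable. By Lemma \ref{normal} it is not finitely generated. If $X'$ is the cover corresponding to $Q'$, then the kernel of $\pi_1(X')\to\Z$ is not finitely generated either. Theorem \ref{factor}(1) gives $(\dagger)$.

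\smallskip
\emph{Case 2: $S=\D$.} The group $\rho(\Gamma)\subseteq\PSL_2(\R)$ is not elementary. If it fixed a point of $\D$, say $0$, then $|p|$ would descend to $X$ and $p$ would be constant. Suppose that a subgroup of finite index fixes a boundary point, say $\infty$ in the upper half plane model. Then $\bar\partial\log\operatorname{Im}p$ descends to a finite cover of $X$. On that compact K\"ahler manifold the nonzero semipositive form $-\ddb\log\operatorname{Im}p$ is exact, which is impossible. A nonelementary subgroup of $\PSL_2(\R)$ is either discrete or dense.

Assume that $\rho(\Gamma)$ is discrete. Then $p$ induces a nonconstant holomorphic map from $X$ to the Riemann surface $\D/\rho(\Gamma)$. Let $X\to C$ be its Stein factorization. The map $p$, and hence $u$, is constant on each component of the preimage of a smooth fiber in $\widetilde X$. So the image of the fiber group in $Q$ fixes a point of $\cH$. It has infinite index by Remark \ref{nofixed}, and $(\dagger)$ holds.

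Assume that $\rho(\Gamma)$ is dense. The closure of $\rho(N)$ is normal in $\PSL_2(\R)$. Since $u$ is $N$-invariant, this closure preserves the nonconstant real analytic map $\operatorname{Re}\phi$ on $\D$. Hence it is trivial, and $\rho$ factors through $Q$. Apply Selberg's lemma to the preimage of $\rho(\Gamma)$ in $\SL_2(\R)$. We get a subgroup $Q'\subseteq Q$ of finite index on which $\rho$ lifts to a representation into $\SL_2(\R)$ with torsion free image $\Lambda$. The group $\Lambda$ is not virtually solvable. Let $X'$ be the cover corresponding to $Q'$, and apply Proposition \ref{ranktwo} to $\pi_1(X')\to Q'\to\Lambda$. Its first alternative gives $(\dagger)$, because $\Lambda$ is infinite.

In the second alternative we have a nonconstant $Q'$-equivariant holomorphic map $P:Y\to\D^r$. Consider the holomorphic embedding
$$\iota:\D\to\ell^2,\qquad\iota(z)=\big(z^k/\sqrt k\big)_{k\geq1}.$$
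It satisfies
$$\|\iota(z)-\iota(z')\|^2=-\log\Big(1-\Big|\frac{z-z'}{1-\overline{z'}z}\Big|^2\Big).$$
The right-hand side is invariant under $\operatorname{Aut}(\D)$. So the action of $\operatorname{Aut}(\D)$ extends to an affine isometric action on the closed real affine span of $\iota(\D)$. Applying $\iota$ to each coordinate of $P$ gives a $Q'$-equivariant pluriharmonic map from $Y$ to a real Hilbert space. It has rank at least two if $dP$ has rank at least two somewhere.

Since $\cost(Q')>1$, Theorem \ref{costone} shows that $dP$ has rank at most one. Hence the image of the induced map $X'\to\D^r/\Lambda$ is a curve. The Stein factorization of this map is a fibration whose fiber group maps trivially to $\Lambda$. As $\Lambda$ is an infinite quotient of $Q'$, we obtain $(\dagger)$.
\end{proof}

\section{Proof of Theorem \ref{main2}}
Theorem \ref{main2} follows from the next, more precise statement.

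\begin{theorem}
Let $X$ be a compact K\"ahler manifold with infinite fundamental group $\Gamma$. Exactly one of the following holds:
\begin{enumerate}
\item $\cost(\Gamma)=1$ and $\beta_1^{(2)}(\Gamma)=0$;
\item there exist a finite \'etale cover $X'\to X$, of degree $d$, and a fibration $X'\to C$ over a curve of genus $g\geq2$ which induces an isomorphism of fundamental groups. In this case
$$\cost(\Gamma)-1=\beta_1^{(2)}(\Gamma)=\frac{2g-2}{d}.$$
\end{enumerate}
\end{theorem}
\begin{proof}
If $\cost(\Gamma)=1$, then $\beta_1^{(2)}(\Gamma)=0$ by Theorem \ref{costfacts}(1).

Assume that $\cost(\Gamma)>1$. By Theorem \ref{main} with $Q=\Gamma$, and by Lemma \ref{orbifold}, there is a finite \'etale cover $X_1$ with a fibration $X_1\to C_1$ and an exact sequence
$$1\longrightarrow\Phi\longrightarrow\pi_1(X_1)\longrightarrow\pi_1(C_1)\longrightarrow1,$$
where $\Phi$ is finite and $C_1$ has genus at least $2$. The centralizer of $\Phi$ has finite index in $\pi_1(X_1)$. It is a central extension of $\pi_1(C_2)$, for some finite \'etale cover $C_2\to C_1$, by the center $Z$ of $\Phi$. The class of this extension in $H^2(C_2,Z)\cong Z$ vanishes on a connected \'etale cover $C\to C_2$ of degree $|Z|$.

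Hence a subgroup $\Gamma'$ of finite index in $\pi_1(X_1)$ maps isomorphically onto $\pi_1(C)$. Let $X'$ be the corresponding cover. The map $X'\to C_1$ lifts to $C$. The Stein factorization of the lift is a branched cover of $C$ inducing an isomorphism of fundamental groups, so the lift has connected fibers.

If $g$ is the genus of $C$, then $\cost(\Gamma')-1=2g-2=\beta_1^{(2)}(\Gamma')$. Both $\cost-1$ and $\beta_1^{(2)}$ are multiplied by the index on passing to a subgroup of finite index. This gives (2).
\end{proof}

\end{document}
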